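\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\e}{\mathrm e}
\newcommand{\dr}{\mathrm d}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{Which weak potentials pin a two-dimensional interface?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that a bounded, compactly supported self-potential of arbitrary sign localizes a uniformly convex $\nabla\phi$ interface on $\Z^2$ at every strength if and only if its Laplace transform is non-positive somewhere on an explicit interval. We also compute the critical exponent of the depinning transition. It is not universal: every value in $[1,\infty]$ occurs.
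\end{abstract}
\maketitle

We consider random interfaces $\phi:\Z^2\to\R$ with the energy
$$
\cH(\phi)=\sum_{x\sim y}V(\phi_x-\phi_y),
$$
each nearest neighbour bond being counted once. Throughout the paper:
\begin{itemize}
\item $V$ is even and of class $C^2$;
\item $1/c_V\le V''\le c_V$ for some constant $c_V\ge1$.
\end{itemize}
For a real number $L\ge3$ let $\Lambda_L=[-L,L]^2\cap\Z^2$ and $\partial\Lambda_L=\Lambda_{L+1}\setminus\Lambda_L$. The free measure $\nu_L^\psi$ is the probability measure proportional to $\e^{-\cH(\phi)}\prod_{x\in\Lambda_L}\dr\phi_x$, with $\phi=\psi$ outside $\Lambda_L$. The free interface is rough: the variance of $\phi_0$ under $\nu_L^0$ is $(g+o(1))\log L$ for a constant $g=g(V)>0$, see \cite{BW}. If $V(t)=\beta t^2/2$, then $g=1/(2\pi\beta)$.

Let $U$ be a bounded measurable function with compact support which does not vanish almost everywhere. Adding the self-potential $\epsilon U$, $\epsilon>0$, gives the measure and the free energy
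$$
P_N=\frac1{Z_N}\,\e^{-\epsilon\sum_{x\in\Lambda_N}U(\phi_x)}\,\nu_N^0,
\qquad
F(\epsilon)=\limsup_{N\to\infty}\frac{\log Z_N}{|\Lambda_N|}.
$$
One always has $F\ge0$, and the interface is said to be pinned when $F>0$. By a \emph{Gibbs state} we mean a translation invariant probability measure on $\R^{\Z^2}$ which has integrable gradients and satisfies the DLR equations for $\cH+\epsilon\sum_xU(\phi_x)$.

An attractive well localizes the interface however shallow it is. This was proved in \cite{DMRR} for Gaussian interactions and in \cite{DV} for convex ones. For $\delta$-pinning, exponential decay of correlations was obtained in \cite{BB} in the Gaussian case and by Ioffe and Velenik \cite{IV} for smooth interactions of the above class. Bolthausen and Velenik \cite{BV} then showed that in the Gaussian case the correlation length is of order $\epsilon^{-1/2}|\log\epsilon|^{3/4}$. All these results concern purely attractive potentials. On the other hand, a shallow well next to a hard wall does not pin \cite{CV}. See \cite{V} for a survey.

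This leaves the question of which weak potentials localize the interface. For a one-dimensional Brownian interface the answer is Simon's criterion \cite{S} for a weakly coupled bound state, namely $\int U\le0$. We answer the question in two dimensions, where the criterion turns out to be different. Put
$$
\hat U(\lambda)=\int\e^{\lambda s}U(s)\,\dr s,\qquad
\lambda_*=\inf\{|\lambda|:\ \lambda\in\R,\ \hat U(\lambda)\le0\},\qquad
\lambda_c=\frac2{\sqrt g},
$$
with $\inf\emptyset=\infty$, and let $\theta=(\lambda_*/\lambda_c)^2$.

\begin{thm}\label{main}
{\rm(a)} If $\lambda_*>\lambda_c$, then for all sufficiently small $\epsilon$ one has $F(\epsilon)=0$, and there is no Gibbs state.

{\rm(b)} If $\lambda_*\le\lambda_c$, then for every $\epsilon>0$ one has $F(\epsilon)>0$, and a Gibbs state exists.

{\rm(c)} If $\lambda_*\le\lambda_c$, then
$$
\lim_{\epsilon\downarrow0}\frac{\log F(\epsilon)}{\log\epsilon}=\frac1{1-\theta}\in[1,\infty].
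$$
The same holds with $\liminf$ in the definition of $F$.
\end{thm}

\begin{rem}
Take a well next to a barrier, $U=A\mathbf 1_{[-1,0)}-\mathbf 1_{[0,1]}$ with $A\ge1$. Then $\lambda_*=\log A$. For $V(t)=\beta t^2/2$ this potential pins at every strength exactly when $A\le\e^{\sqrt{8\pi\beta}}$. At $\beta=1$ the barrier may thus be $150$ times stronger than the well. Above the threshold, a penetrable barrier of height $O(\epsilon)$ already prevents pinning, as the hard wall does in \cite{CV}. Below it the exponent is $(1-\log^2\!A/(8\pi\beta))^{-1}$, which varies continuously with $A$ and with the temperature. The theorem does not assert exponential decay of correlations, and we leave that question open.
\end{rem}

The following heuristic explains the result. Suppose that the interface fluctuates freely up to a length $L$ around the height $\lambda g\log L$. On the support of $U$ the density of $\phi_0$ is then about $L^{-g\lambda^2/2}\e^{\lambda s}$. So the energy per site is about $\epsilon L^{-g\lambda^2/2}\hat U(\lambda)$, while the confinement costs about $L^{-2}$. For large $L$ there is a net gain if $\hat U(\lambda)<0$ and $g\lambda^2/2<2$, and optimizing gives (c). This is the linear renormalization by which Br\'ezin, Halperin and Leibler \cite{BHL} and Fisher and Huse \cite{FH} predicted non-universal exponents for wetting.

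The main difficulty lies in the upper bounds, which have to exclude every other strategy on arbitrarily large scales. Given the field outside a large box, the density of $\phi_0$ on the support of $U$ is nearly proportional to $\e^{\sigma s}$ for a random slope $\sigma$. Only contacts with $|\sigma|\ge\lambda_*-o(1)$ can gain energy. We show that the slope is almost conserved as the box grows, and that a steep slope makes the contact very unlikely. Every error along the way is compared with the density of contacts itself. This is what allows us to conclude in (a) that the density is exactly zero.

\medskip
We fix some conventions. Rescaling $\epsilon$, we assume that $|U|\le1$. Let $U$ vanish outside $[-a,a]$ and put $I=[-a-1,a+1]$. We always write $k=\log L$. Positive constants $c,C$ may depend on $V$, $U$ and parameters declared fixed, but not on $\epsilon$, the scales or the boundary conditions. Three known facts will be used.

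\smallskip
(T1) \emph{Comparison with Gaussian measures.} The Hessian of $\cH$ dominates $c_V^{-1}$ times the Dirichlet form. By Caffarelli's theorem \cite{C}, $\nu=\nu_L^\psi$ is the image of a standard Gaussian vector under a map which is $\sqrt{c_V}$-Lipschitz into the Dirichlet norm, and hence $C\sqrt k$-Lipschitz into the supremum norm. The same is true after fixing $\phi_0$, after a linear tilt, and after adding a mass to both $\cH$ and the Dirichlet form. The standard Gaussian inequalities \cite{L} therefore carry over. Linear functionals are sub-Gaussian about their means, with variance parameter at most $c_V$ times their variance under the corresponding Gaussian free field. Lipschitz functions satisfy Gaussian concentration and isoperimetry. Moreover,
\begin{equation}\label{poinc}
\nu\big(|f-\nu(f)|\big)\le C\sqrt k\;\nu\Big(\sum_x|\partial_xf|\Big).
\end{equation}
Finally, by Talagrand's inequality, any $P\ll\nu$ can be coupled with $\nu$ so that the expected Dirichlet energy of the difference is at most $2c_V\mathsf H(P|\nu)$, where $\mathsf H$ is the relative entropy.

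\smallskip
(T2) \emph{Coupling of boundary conditions} \cite{FS}. If $\psi\ge\psi'$, the stationary Langevin dynamics for $\nu_L^\psi$ and $\nu_L^{\psi'}$, driven by the same noise, have a difference $w\ge0$. In particular $\nu_L^\psi$ is stochastically increasing in $\psi$. In $\Lambda_L$ the difference solves $\partial_\tau w_x=\sum_{y\sim x}a_{xy}(\tau)(w_y-w_x)$ with symmetric $a_{xy}\in[1/c_V,c_V]$. The parabolic Harnack inequality and the H\"older estimate which follows from it give $\gamma>0$ such that
\begin{equation}\label{harnack}
\max_{x\in\Lambda_r}|w_x(0)-w_0(0)|\le C(r/L)^\gamma\,w_0(L^2),\qquad 1\le r\le cL.
\end{equation}
See \cite[Theorem 1.6 and Proposition 1.7]{DHZ}, which apply after adding loops to make the vertex conductances constant.

\smallskip
(T3) \emph{Large heights} \cite[Theorems 1.3 and 1.4]{BW}. For fixed $C$, if $v\in\Lambda_N$ is at distance $\Delta$ from the boundary and $0<u<C\log\Delta$, then
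$$
\nu_N^0(\phi_v\ge u)\le\exp\big(-u^2/(2g\log\Delta)+o(\log\Delta)\big).
$$
For $0<t<\lambda_c$, the number of $v\in\Lambda_N$ with $\phi_v\ge gt\log N$ is $N^{2-gt^2/2+o(1)}$ in $\nu^0_N$-probability.

\medskip
Let us call a \emph{state} either the zero measure or a Gibbs state multiplied by a number in $(0,1]$. For a state $\mu$, let $\mu\nu_L$ be the measure obtained by resampling the field in $\Lambda_L$ from the free measure. Let $\cT_L$ be the event that on $\partial\Lambda_L$ the field takes both a value larger than $k^3$ and a value smaller than $-k^3$. With $\|\cdot\|$ the total variation norm, put
$$
\rho=\mu(\phi_0\in I),\qquad d_L=\|\mu-\mu\nu_L\|+\mu(\cT_L).
$$
Our upper bounds rest on the following estimate.

\begin{thm}\label{key}
Assume that $\theta>0$. There is a number $\alpha_*$, equal to $2\theta$ if $\theta\le1$ and larger than $2$ if $\theta>1$, with the following property. Fix $0<\alpha<\alpha_*$ and $0<\kappa<1$. Then there exist $K\ge4$ and $C$ such that, for all sufficiently large $L_0$, all $\epsilon\le L_0^{-3K}$, all states $\mu$ and all $n\ge1$,
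\begin{equation}\label{keybound}
\rho\le CL_n^{-\alpha}+C\sum_{j=0}^{n-1}L_j^{-\alpha}\big(d_{L_j}+d_{L_{j+1}}\big),
\qquad\text{where } L_{j+1}=L_j^{1+\kappa}.
\end{equation}
\end{thm}

We first deduce Theorem~\ref{main}, and prove Theorem~\ref{key} afterwards. Propositions~\ref{density}--\ref{moments} below do not depend on it.

\bigskip
\noindent{\it Proof of Theorem~\ref{main}:}\ \
Let $p_L(s,\psi)$ be the density of $\phi_0$ under $\nu_L^\psi$. Its \emph{slope} is $\sigma_L(s,\psi)=\partial_s\log p_L(s,\psi)$. We omit arguments when no confusion can arise.

\begin{prop}\label{density}
For all $s,\psi,\psi'$,
$$
c/k\le-\partial_s\sigma_L\le C/k,\qquad
|\sigma_L(s,\psi)-\sigma_L(s,\psi')|\le C\|\psi-\psi'\|_\infty/k .
$$
\end{prop}

\noindent{\it Proof:}\ \
Let $f$ equal $1$ at the origin, vanish outside $\Lambda_L$ and be harmonic elsewhere, so that $\|\nabla f\|_2^2\asymp1/k$. Then $p_L(s)$ is proportional to $\int\e^{-\cH(sf+\zeta)}\dr\zeta$, where $\zeta_0=0$ and $\zeta=\psi$ outside $\Lambda_L$. Hence $-\partial_s\sigma_L$ is the mean of $\partial_s^2\cH$ minus a variance, and is at most $c_V\|\nabla f\|_2^2$. Since $f$ minimizes the Dirichlet energy, $\cH(sf+\zeta)-s^2\|\nabla f\|_2^2/(2c_V)$ is jointly convex. Pr\'ekopa's theorem gives the lower bound.

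Next, $\sigma_L(s,\psi)=\sum_{y\sim0}\nu_L^\psi(V'(\phi_y-s)\,|\,\phi_0=s)$ is increasing in $\psi$, by the coupling of (T2) in $\Lambda_L\setminus\{0\}$. Also $\sigma_L(s,\psi+h)=\sigma_L(s-h,\psi)$ for constant $h$. So the second claim follows from the first. \qed

\medskip
It follows that $\max p_L\asymp k^{-1/2}$ and that the mean lies within $C\sqrt k$ of the mode. Both facts hold for exponential tilts of $p_L$ as well. Furthermore, there is $c_1>0$ such that, whenever $s_1$ lies between the mode and $s$,
\begin{equation}\label{curv}
\e^{-Ck(\sigma_L(s)^2-\sigma_L(s_1)^2)}\le\frac{p_L(s)}{p_L(s_1)}\le\e^{-c_1k(\sigma_L(s)^2-\sigma_L(s_1)^2)}.
\end{equation}
In particular,
\begin{equation}\label{crude}
ck^{-1/2}L^{-C\sigma_L^2}\le p_L\le CL^{-c_1\sigma_L^2}.
\end{equation}

Write $S=\sum_{x\in\Lambda_L}U(\phi_x)$ and $\cN=\#\{x\in\Lambda_L:\phi_x\in I\}$, and let $P^\psi$ be the probability measure proportional to $\e^{-\epsilon S}\nu_L^\psi$. Applying the bound on the maximum of the density around each site, we get $\nu_L^\psi(\cN)=o(L^2)$ uniformly in $\psi$. By Jensen's inequality,
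\begin{equation}\label{entropy}
-o(L^2)\le\log\nu_L^\psi(\e^{-\epsilon S})=-\epsilon P^\psi(S)-\mathsf H(P^\psi|\nu_L^\psi).
\end{equation}
In particular $F\ge0$.

\begin{prop}\label{states}
Every state satisfies $\mu(U(\phi_0))\le0$ and, if $k^3\ge a+1$,
$$
\|\mu-\mu\nu_L\|\le C\epsilon\rho L^2\sqrt k,\qquad \mu(\cT_L)\le C\rho L.
$$
\end{prop}

\noindent{\it Proof:}\ \
For the first claim, integrate \eqref{entropy} with respect to $\mu$, divide by $|\Lambda_L|$ and let $L\to\infty$.

For the second it suffices to show that $\|P^\psi-\nu_L^\psi\|\le C\epsilon\sqrt k\,P^\psi(\cN)$, and we may assume that $\epsilon P^\psi(\cN)\le1/4$. Choose a smooth $\chi:\R\to[0,1]$, equal to $1$ on $[-a,a]$ and supported in $I$. Put $S'=\sum_{x\in\Lambda_L}\chi(\phi_x)$, and let $P'$ be the probability measure proportional to $\e^{-\epsilon S'}\nu_L^\psi$. It is obtained from $P^\psi$ by the weight $\e^{-\epsilon(S'-S)}\in[1-2\epsilon\cN,1]$. Therefore
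$$
\|P'-P^\psi\|\le4\epsilon P^\psi(\cN),\qquad P'(\cN)\le2P^\psi(\cN).
$$
The density $f=\dr P'/\dr\nu_L^\psi$ satisfies $\sum_x|\partial_xf|\le C\epsilon\cN f$. By \eqref{poinc}, $\|P'-\nu_L^\psi\|\le C\epsilon\sqrt k\,P'(\cN)$, as required.

For the third claim, let $b$ be smooth and non-decreasing, equal to $0$ on $(-\infty,a]$ and to $1$ on $[a+1,\infty)$. Since $bU=0$, integration by parts in $\phi_0$ gives
$$
\sum_{y\sim0}\mu\big(b(\phi_0)V'(\phi_0-\phi_y)\big)=\mu(b'(\phi_0))\le C\rho.
$$
By translation invariance, the left side equals
$$
\sum_{y\in\{e_1,e_2\}}\mu\big((b(\phi_0)-b(\phi_y))V'(\phi_0-\phi_y)\big).
$$
The integrand is non-negative, and is at least $2/c_V$ when the field jumps over $I$ along the bond. Such a jump therefore has measure at most $C\rho$. On $\cT_L$, the circuit $\partial\Lambda_L$ contains either such a bond or a site with height in $I$. \qed

\begin{prop}\label{limit}
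For every $\epsilon>0$ there is a state $\mu$ such that $F(\epsilon)\le\epsilon\rho$ and
$\mu(\cT_L)\le C\epsilon\rho L^2+C\e^{-ck^5}$ for all $L$.
\end{prop}

\noindent{\it Proof:}\ \
Let $\mu_N$ be the law under $P_N$ of the field seen from a uniformly chosen site of $\Lambda_N$, and let $\rho_N=\mu_N(\phi_0\in I)$. By \eqref{entropy}, both $\log Z_N$ and $\mathsf H(P_N|\nu_N^0)$ are at most $(\epsilon\rho_N+o(1))|\Lambda_N|$. By (T1) we can couple $\phi\sim P_N$ and $\phi'\sim\nu_N^0$ so that $\|\nabla(\phi-\phi')\|_2^2$ has mean at most $C(\epsilon\rho_N+o(1))|\Lambda_N|$. In particular, the gradients have bounded second moments under $\mu_N$.

Take a subsequence along which the $\limsup$ defining $F$ is attained and $\mu_N$ converges weakly on $[-\infty,\infty]^{\Z^2}$. The limit is translation invariant and, the gradients being tight, almost surely either all its heights are finite or none is. Let $\mu$ be its restriction to $\R^{\Z^2}$. The DLR kernels are continuous in the boundary condition, so the DLR equations pass to the limit. Thus $\mu$ is a state. Since $I$ is closed, $\limsup\rho_N\le\rho$ along the subsequence, and so $F\le\epsilon\rho$.

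Let $x+\Lambda_{L+1}\subset\Lambda_N$. If $\cT_L$ occurs around $x$, then either $\phi'$ or $\phi-\phi'$ has oscillation larger than $k^3$ in this box. The first alternative has probability at most $C\e^{-ck^5}$ by (T1). The second forces $\phi-\phi'$ to have Dirichlet energy at least $c$ in the box, since effective resistances in the box are $O(k)$. By Markov's inequality its probability, averaged over $x$, is at most $CL^2(\epsilon\rho_N+o(1))$. As $\cT_L$ is open, the bound passes to $\mu$. \qed

\medskip
We can now prove (a). Let $\theta>1$, and choose $\alpha,\kappa$ with $2(1+\kappa)<\alpha<\alpha_*$. By Proposition~\ref{states}, $d_L\le C\rho L^2\sqrt k$. If $L_0$ is fixed large enough, the last term of \eqref{keybound} is at most $\rho/2$ for every $n$. Letting $n\to\infty$, we get $\rho=0$ for every state, as soon as $\epsilon\le L_0^{-3K}$. A Gibbs state would have $\rho>0$ by the DLR equations, so there is none. Proposition~\ref{limit} gives $F(\epsilon)=0$.

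Next comes the upper bound on $F$ in (c). For $\theta=0$ it is the trivial bound $F\le\epsilon$. For $0<\theta\le1$, fix $\alpha<2\theta$ and $\kappa$, take the state of Proposition~\ref{limit}, and put $L_0=\epsilon^{-1/(3K)}$. Let $n\ge1$ be the largest index with $\epsilon L_n^{2-\alpha+3\kappa}\le1$. We have $d_L\le C\epsilon\rho L^2\sqrt k+C\e^{-ck^5}$ and $L_j^{-\alpha}\le L_{j+1}^{-\alpha+2\kappa}$. Hence the last term of \eqref{keybound} is at most
$$
C\rho\sum_{j\ge1}L_j^{-\kappa}\sqrt{\log L_j}+C\e^{-c|\log\epsilon|^5}.
$$
The sum tends to zero with $\epsilon$. By the maximality of $n$, for small $\epsilon$,
$$
F(\epsilon)/\epsilon\le\rho\le C\epsilon^{\alpha/((1+\kappa)(2-\alpha+3\kappa))}.
$$
As $\kappa\downarrow0$ and $\alpha\uparrow2\theta$, the exponent tends to $\theta/(1-\theta)$. This is the required bound.

\medskip
For the lower bounds, and again for Theorem~\ref{key}, we need exponential moments of $\phi_0$. Put $\Phi_L(t)=\log\nu_L^0(\e^{t\phi_0})$. This function is even and $0\le\Phi_L''\le Ck$. Call a family of random variables $Y$, indexed by $L$, \emph{negligible} if $\log\mathbb E\e^{t|Y|}=o(k)$ for every $t>0$. By H\"older's inequality with exponent close to $1$, the property ``$\log\mathbb E\e^{tX}=\Phi_L(t)+o(k)$ for every $t$'' is preserved when a negligible variable is added to $X$.

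Let $A_L$ be the average of the field over $\Lambda_r$, where $r=Lk^{-5/\gamma}$. Under $\nu_L^\psi$ it is sub-Gaussian with variance parameter $O(\log k)$, so that $A_L-\nu_L^\psi(A_L)$ is negligible. The use of parabolic regularity in the next proof follows an idea of Miller \cite{M}.

\begin{prop}\label{moments}
Fix $t\in\R$ and let $L\to\infty$.

{\rm(i)} Uniformly over $\psi$ such that $\psi\ge-k^4$ on $\partial\Lambda_L$ and $\nu_L^\psi(\phi_0)\le k^4$,
$$
\log\nu_L^\psi\big(\e^{t(\phi_0-A_L)}\big)=\Phi_L(t)+o(k).
$$

{\rm(ii)} Let $\pi$, depending on $L$, be the law of a centred field. Suppose that the $\phi_x$, $x\in\Lambda_{L+1}$, are sub-Gaussian with variance parameter $O(k)$, and that $A_L$ is sub-Gaussian with variance parameter $o(k)$. Suppose that the conditional law in $\Lambda_L$ is proportional to $\e^{-u\sum_{\Lambda_L}\phi_x^2}\nu_L^\psi$, where $0\le u\le L^{-2}k^{-7}$. Then $\log\pi(\e^{t\phi_0})=\Phi_L(t)+o(k)$.

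{\rm(iii)} If $|t|<\lambda_c$, then $\Phi_L(t)=(gt^2/2+o(1))k$.
\end{prop}

\noindent{\it Proof:}\ \
(i) Adding a constant, we may assume that $\psi\ge0$ and $\nu_L^\psi(\phi_0)\le2k^4$. Couple the field $\phi$ with the zero boundary field $\phi'$ as in (T2). By (T1), $w_0(L^2)\le3k^4$ outside an event of probability $C\e^{-ck^7}$. Outside this event, \eqref{harnack} shows that at time $0$ the variable
$$
Y=(\phi_0-A_L(\phi))-(\phi'_0-A_L(\phi'))
$$
satisfies $|Y|\le1$. Also, $Y$ is sub-Gaussian about its mean with variance parameter $O(k)$. So its mean is $O(\sqrt k)$, and the Cauchy--Schwarz inequality on the exceptional event shows that $Y$ is negligible. Since $A_L(\phi')$ is negligible too, (i) follows.

(ii) Outside an event of $\pi$-probability $C\e^{-ck^3}$, the boundary condition satisfies $|\psi|\le k^2$ on $\partial\Lambda_L$. For such $\psi$, (T1) and (T2) show that $\max_{\Lambda_L}|\phi|\le k^3$ outside an event of $\nu_L^\psi$-probability $C\e^{-ck^5}$. When this bound holds, $u\sum\phi_x^2=O(1/k)$. So the conditional density of $\pi$ with respect to $\nu_L^\psi$ is at most $2$ everywhere, and at least $1/2$ when $\max_{\Lambda_L}|\phi|\le k^3$. By Cauchy--Schwarz, both exceptional events contribute $o(1)$ to the mean of $\e^{t(\phi_0-A_L)}$. Now apply (i), and add the negligible variable $A_L$.

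(iii) The upper bound follows from the tail estimate in (T3), with (T1) for larger heights. Let $0<t<\lambda_c$. By the second part of (T3), some $v\in\Lambda_N$ satisfies
$$
\nu_N^0(\phi_v\ge gt\log N)\ge N^{-gt^2/2-o(1)}.
$$
Its distance $\Delta$ to the boundary is at least $N^c$ by (T1), and then $\Delta=N^{1-o(1)}$ by (T3). Part (ii), with $L=\Delta/2$ and $u=0$, applies to $\nu_N^0$ seen from $v$ and also to $\nu_N^0$ seen from the origin. Therefore
$$
\Phi_N(t)=\log\nu_N^0(\e^{t\phi_v})+o(\log N)\ge(gt^2/2-o(1))\log N.
$$
\qed

\medskip
We turn to the lower bounds on $F$, all of which hold for the $\liminf$. By Jensen's inequality $\epsilon^{-1}\log Z_N$ is non-decreasing in $\epsilon$, so only small $\epsilon\le1$ need be considered.

Let $R=Lk^4$, and let $\pi_N$ be the zero boundary measure in $\Lambda_N$ with the energy $\cH+\sum_x\phi_x^2/(2R^2)$. In the coupling (T2) the mass adds a killing rate, so the influence of the boundary decays exponentially. Hence $\pi_N$ converges, uniformly in the bulk, to a centred measure $\pi$ which has all the symmetries of the lattice. By (T1) and Proposition~\ref{moments},
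\begin{equation}\label{massive}
\log\pi(\e^{t\phi_0})=(gt^2/2+o(1))k,\qquad|t|<\lambda_c.
\end{equation}
Interpolating in the squared mass $u$ and bounding the variances by (T1),
$$
\mathsf H(\pi_N|\nu_N^0)\le-\log\nu_N^0\big(\e^{-\sum\phi_x^2/(2R^2)}\big)\le C|\Lambda_N|\int_0^{R^{-2}}\log\frac1u\,\dr u\le\frac{Ck}{R^2}|\Lambda_N|.
$$
Our trial measure is $\pi_N$ shifted by a constant $h$ in $\Lambda_N$. The shift adds only $O(h^2N)$ to the entropy.

Let $\nu_\circ^\psi$ be the free law of $\phi_0$ given its four neighbours $\psi$, and put
$$
\Gamma(\psi)=\log\nu_\circ^\psi(\e^{-\epsilon U})+\epsilon\,\nu_\circ^\psi(U).
$$
This function is bounded and continuous. It is strictly positive, because $U$ is not almost everywhere constant. In $Z_N$ we integrate out the even sites exactly, and then apply Jensen's inequality with the trial measure. The conditional law of $\phi_0$ under $\pi$ differs from $\nu^\psi_\circ$ by $O(k/R^2)$ in mean total variation. So, for large $L$ and every $h$,
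\begin{equation}\label{trial}
F(\epsilon)\ge\epsilon G(h)+\tfrac12\pi\big(\Gamma(\phi+h)\big)-L^{-2},
\qquad G(h)=-\pi\big(U(\phi_0+h)\big).
\end{equation}

We find a good $h$ by averaging. Fix $\lambda$ with $|\lambda|<\lambda_c$. Let $M=\pi(\e^{-\lambda\phi_0})$ and $\pi^\lambda=M^{-1}\e^{-\lambda\phi_0}\pi$. Under $\pi^\lambda$, the height $\phi_0$ is sub-Gaussian with variance parameter $O(k)$. Its mean is $-h_\lambda$, where $h_\lambda=(g\lambda+o(1))k$ by \eqref{massive} and convexity. Put $W=[h_\lambda-k^{3/4},h_\lambda+k^{3/4}]$. Then
\begin{equation}\label{window}
\int_{W^c}\e^{\lambda h}|G(h)|\,\dr h\le CM\e^{-c\sqrt k},\qquad
M\e^{-\lambda h}=L^{-g\lambda^2/2+o(1)}\ \text{ on }W,
\end{equation}
and, for real $\tau$,
\begin{equation}\label{fourier}
\int\e^{(\lambda+i\tau)h}G(h)\,\dr h=-M\,\hat U(\lambda+i\tau)\,\pi^\lambda(\e^{-i\tau\phi_0}).
\end{equation}

Suppose first that $\theta<1$. Choose $\lambda$ with $|\lambda|=\lambda_*$ and $\hat U(\lambda)\le0$. Let $q\ge0$ be the order to which the entire function $\hat U$ vanishes at $\lambda$. For $\tau=c/\sqrt k$ with $c$ small, $|\pi^\lambda(\e^{-i\tau\phi_0})|\ge1/2$. So \eqref{fourier} gives $\int\e^{\lambda h}|G|\,\dr h\ge cMk^{-q/2}$, while for $\tau=0$ it gives $\int\e^{\lambda h}G\,\dr h\ge0$. The positive part of $\e^{\lambda h}G$ thus has integral at least $cMk^{-q/2}$. By \eqref{window}, some $h\in W$ satisfies $G(h)\ge L^{-2\theta-o(1)}$. For small $\delta>0$ choose $L=\epsilon^{-1/(2-2\theta-\delta)}$. Then \eqref{trial} gives $F(\epsilon)\ge L^{-2}$ for small $\epsilon$, which is the lower bound in (c).

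Suppose now that $\theta=1$, so that $\hat U$ vanishes at one of the points $\pm\lambda_c$. Fix $\epsilon$. Integration by parts gives
$$
\sum_{y\sim0}\pi^\lambda\big(V'(\phi_0-\phi_y)\big)=-\lambda+h_\lambda/R^2.
$$
The four terms are equal by symmetry, and $\phi_0-\phi_y$ has bounded variance by (T1). Hence these gradients are tight under $\pi^\lambda$, uniformly in $L$ and in $|\lambda|<\lambda_c$. Restricting to bounded gradients and to $|\phi_0+h|\le1$, we obtain, for large $L$,
$$
\int_W\e^{\lambda h}\pi\big(\Gamma(\phi+h)\big)\dr h
=M\pi^\lambda\Big(\int_W\e^{\lambda(\phi_0+h)}\Gamma(\phi+h)\,\dr h\Big)\ge c_\epsilon M,
$$
where $c_\epsilon>0$ does not depend on $\lambda$ or $L$. Fix $\lambda\in(-\lambda_c,\lambda_c)$ so close to the zero of $\hat U$ that $\epsilon\hat U(\lambda)\le c_\epsilon/4$. By \eqref{window} and \eqref{fourier}, for some $h\in W$ the first two terms in \eqref{trial} add up to at least $L^{-g\lambda^2/2-o(1)}$. Since $g\lambda^2/2<2$, taking $L$ large gives $F(\epsilon)>0$.

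In both cases the state of Proposition~\ref{limit} is non-zero, and its normalization is a Gibbs state. This proves (b) and (c). \qed

\bigskip
\noindent{\it Proof of Theorem~\ref{key}:}\ \
With $c_1$ as in \eqref{curv}, put
$$
\alpha(\lambda)=\tfrac g2\min(\lambda,\lambda_c)^2+c_1(\lambda^2-\lambda_c^2)_+,\qquad\alpha_*=\alpha(\lambda_*).
$$
Fix $0<\lambda<\lambda_*$ with $\alpha<\alpha(\lambda)$, and fix $K\ge4$ with $c_1\lambda^2K\ge\alpha$. We begin with a sharp version of \eqref{crude}.

\begin{prop}\label{steep}
Let $L$ be large, and let either $\psi\ge-k^4$ on $\partial\Lambda_L$ or $\psi\le k^4$ on $\partial\Lambda_L$. If $s\in I$ and $|\sigma_L(s,\psi)|\ge\lambda$, then $p_L(s,\psi)\le L^{-\alpha}$.
\end{prop}

\noindent{\it Proof:}\ \
By \eqref{crude} we may assume that $|\sigma_L(s)|\le C$. Then $\nu_L^\psi(\phi_0)=O(k)$ by Proposition~\ref{density}. By symmetry we may also assume that $\psi\ge-k^4$. With $m=\nu_L^\psi(A_L)$, Proposition~\ref{moments} gives
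$$
\Psi(t):=\log\nu_L^\psi\big(\e^{t(\phi_0-m)}\big)=(gt^2/2+o(1))k,\qquad|t|<\lambda_c,
$$
uniformly in $\psi$. By convexity, $\Psi'(t)=(gt+o(1))k$.

Fix $0<\lambda_1<\min(\lambda,\lambda_c)$. Let $s_1$ be the point between the mode and $s$ at which the slope is $t=\pm\lambda_1$. The law of $\phi_0$ tilted by $\e^{-t\phi_0}$ has mode $s_1$ and mean $m+\Psi'(-t)$. Hence $s_1-m=-(gt+o(1))k$. The tilted density is bounded, so
$$
p_L(s_1)\le C\e^{t(s_1-m)+\Psi(-t)}=L^{-g\lambda_1^2/2+o(1)}.
$$
By \eqref{curv}, $p_L(s)\le p_L(s_1)L^{-c_1(\lambda^2-\lambda_1^2)}$. It remains to take $\lambda_1$ close enough to $\min(\lambda,\lambda_c)$. \qed

\medskip
From now on $p_L$ and $\sigma_L$ are regarded as functions of $(s,\phi)\in I\times\R^{\Z^2}$, and $\E$ denotes integration with respect to $\dr s\otimes\mu$. Thus $\E[p_L]=\mu\nu_L(\phi_0\in I)$. The quantity we follow through the scales is the density of steep and unlikely contacts,
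$$
D_L(t)=\E\big[p_L;\ |\sigma_L|\ge t,\ p_L\le L^{-\alpha}\big].
$$
It is non-increasing in $t$. Its integrand is at most $L^{-\alpha}$, which is why resampling affects it so little.

\begin{prop}\label{step}
Let $\ell$ be large and $2\ell\le L\le\ell^K$. Put $\delta=(\log\ell)^{-1/4}$ and $\eta=C\e^{-c\sqrt{\log\ell}}$, with suitable constants. For $\lambda\le t\le\lambda+1$,
\begin{align}
(1-2\eta)D_L(t+\delta)&\le D_\ell(t)+C\ell^{-\alpha}(d_\ell+d_L),\label{in}\\
D_\ell(t+2\delta)&\le D_L(t)+\eta D_\ell(t+\delta)+C\ell^{-\alpha}(\rho+d_\ell+d_L).\label{out}
\end{align}
If $L=\ell^K$, then also
\begin{equation}\label{all}
\E\big[p_L;\ |\sigma_L|\ge t+\delta\big]\le2D_\ell(t)+C\ell^{-\alpha}\big(d_\ell+\|\mu-\mu\nu_L\|\big).
\end{equation}
\end{prop}

\noindent{\it Proof:}\ \
Fix $s\in I$ and the configuration $\psi$ outside $\Lambda_L$, and let $Q=\nu_L^\psi(\,\cdot\,|\,\phi_0=s)$. If $f$ depends only on the heights outside $\Lambda_\ell$, then
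\begin{equation}\label{bayes}
\nu_L^\psi(p_\ell f)=p_L\,Q(f).
\end{equation}
Differentiating $p_L=\nu_L^\psi(p_\ell)$ in $s$, we find that $Q(\sigma_\ell)=\sigma_L$. By Proposition~\ref{density} and (T1), under $Q$ the slope $\sigma_\ell$ is a $C/\sqrt{\log\ell}$-Lipschitz function of a standard Gaussian vector. Therefore
\begin{equation}\label{conc}
Q(|\sigma_\ell-\sigma_L|\ge\delta)\le\eta .
\end{equation}
Furthermore,
\begin{equation}\label{ratio}
Q(|\sigma_\ell|\ge t+2\delta)\le\eta\,Q(|\sigma_\ell|\ge t+\delta)\qquad\text{if }|\sigma_L|\le t.
\end{equation}
Indeed, let $T$ be the standard normal tail function. For either sign, \eqref{conc} gives $Q(\pm\sigma_\ell\ge t+\delta)=T(z)$ with $z\in[0,\infty]$. By Gaussian isoperimetry, $Q(\pm\sigma_\ell\ge t+2\delta)\le T(z+r)\le\e^{-r^2/2}T(z)$ with $r=c\delta\sqrt{\log\ell}$.

Next we bound the probability of the event $\cB=\{|\sigma_\ell|\ge\lambda,\ p_\ell>\ell^{-\alpha}\}$. Let $\cE$ be the set of $\psi$ with $\nu_L^\psi(\cT_\ell)>1/2$. Then
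\begin{equation}\label{exc}
\mu(\cE)\le2\mu\nu_L(\cT_\ell)\le2\big(d_\ell+\|\mu-\mu\nu_L\|\big).
\end{equation}
Let $\psi\notin\cE$. One of the events $\{\min_{\partial\Lambda_\ell}\phi\ge-\log^3\ell\}$ and $\{\max_{\partial\Lambda_\ell}\phi\le\log^3\ell\}$ has $\nu_L^\psi$-probability at least $1/4$. By concentration, the same event with $\log^4\ell$ in place of $\log^3\ell$ fails with probability at most $C\e^{-c\log^7\ell}$. Proposition~\ref{steep} now gives $\nu_L^\psi(\cB)\le C\e^{-c\log^7\ell}$.

By \eqref{crude}, there is a constant $C_0\ge\lambda$ such that $|\sigma_\ell|\le C_0$ on $\cB$. If $|\sigma_L|>C_0+1$, then $Q(\cB)\le\eta$ by \eqref{conc}. If $|\sigma_L|\le C_0+1$, then $p_L\ge\ell^{-C}$ and $p_\ell\le C$ by \eqref{crude}, so $Q(\cB)\le C\e^{-c\log^7\ell}$ by \eqref{bayes}. Thus, for $\psi\notin\cE$,
\begin{equation}\label{bad}
Q(\cB)\le\eta,\qquad\text{and}\qquad Q(\cB)\le\ell^{-\alpha}\ \text{ if }|\sigma_L|\le\lambda+1 .
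\end{equation}

Put $X(t)=p_L\,Q(|\sigma_\ell|\ge t,\ p_\ell\le\ell^{-\alpha})$. By \eqref{bayes}, $X(t)\le\ell^{-\alpha}$, and $\E[X(t)]$ is the quantity $D_\ell(t)$ computed with $\mu\nu_L$ in place of $\mu$. Hence
\begin{equation}\label{resample}
\big|\E[X(t)]-D_\ell(t)\big|\le C\ell^{-\alpha}\|\mu-\mu\nu_L\|.
\end{equation}
If $\psi\notin\cE$ and $|\sigma_L|\ge t+\delta$, then $X(t)\ge(1-2\eta)p_L$ by \eqref{conc} and \eqref{bad}. So
$$
(1-2\eta)\,\E\big[p_L;\ |\sigma_L|\ge t+\delta,\ \cE^c\big]\le D_\ell(t)+C\ell^{-\alpha}\|\mu-\mu\nu_L\|.
$$
The contribution of $\cE$ is bounded using \eqref{exc}. For \eqref{in}, the integrand is at most $L^{-\alpha}$ by definition. For \eqref{all}, it is at most $CL^{-c_1\lambda^2}\le C\ell^{-\alpha}$ by \eqref{crude} and the choice of $K$. This proves both inequalities.

For \eqref{out} we bound $X(t+2\delta)$ in three cases.
\begin{itemize}
\item On $\cE\cup\cT_L$ it is at most $\ell^{-\alpha}$. This contributes at most $C\ell^{-\alpha}(d_\ell+d_L)$.
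\item Outside this set, if $|\sigma_L|\ge t$, it is at most $p_L$, and $p_L\le L^{-\alpha}$ by Proposition~\ref{steep}. This contributes at most $D_L(t)$.
\item Outside this set, if $|\sigma_L|<t$, it is at most $\eta X(t+\delta)+\ell^{-\alpha}p_L$, by \eqref{ratio} and \eqref{bad}.
\end{itemize}
Since $\E[p_L]\le\rho+d_L$, two applications of \eqref{resample} give \eqref{out}. \qed

\medskip
It remains to iterate. Below, $o(1)$ refers to $L_0\to\infty$ and is uniform in $\mu$, $n$ and $\epsilon\le L_0^{-3K}$. Put $L_*=L_0^K$. By Proposition~\ref{states},
\begin{equation}\label{small}
\|\mu-\mu\nu_{L_0}\|+\|\mu-\mu\nu_{L_*}\|\le o(1)\rho .
\end{equation}
Let $\delta_j,\eta_j$ be the values of $\delta,\eta$ for $\ell=L_j$. Both $\bar\delta=\sum_{j\ge0}\delta_j$ and $\sum_{j\ge0}\eta_j$ are $o(1)$. Write
$$
\Sigma=\sum_{j=0}^{n-1}L_j^{-\alpha}\big(\rho+d_{L_j}+d_{L_{j+1}}\big).
$$
By \eqref{small}, $D_{L_0}(\lambda)\le\E[p_{L_0}]\le2\rho$. Iterating \eqref{in}, we get
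$$
D_{L_j}(\lambda+\bar\delta)\le C(\rho+\Sigma),\qquad0\le j\le n.
$$
This controls the middle term of \eqref{out}. Apply \eqref{out} with $\ell=L_j$, $L=L_{j+1}$ and $t=\lambda+\bar\delta+2\sum_{i>j}\delta_i$, and sum over $j<n$. As $D_{L_n}\le CL_n^{-\alpha}$, we obtain
$$
D_{L_0}(\lambda+3\bar\delta)\le C(L_n^{-\alpha}+\Sigma)+o(1)\rho.
$$
By \eqref{all} with $\ell=L_0$, and \eqref{small},
\begin{equation}\label{few}
B:=\E\big[p_{L_*};\ |\sigma_{L_*}|\ge\lambda+4\bar\delta\big]\le C(L_n^{-\alpha}+\Sigma)+o(1)\rho .
\end{equation}

Only at this point does the shape of $U$ enter. Fix $\lambda'\in(\lambda,\lambda_*)$, so that $\hat U\ge c>0$ on $[-\lambda',\lambda']$. By Proposition~\ref{density}, uniformly in $\psi$ and $s\in I$,
$$
\sigma_{L_*}(s)=\sigma_{L_*}(0)+o(1),\qquad p_{L_*}(s)=p_{L_*}(0)\,\e^{\sigma_{L_*}(0)s}(1+o(1)).
$$
If $|\sigma_{L_*}(0)|\le\lambda'$, it follows that $\nu_{L_*}^\psi(U(\phi_0))\ge c_0\,\nu_{L_*}^\psi(\phi_0\in I)$ for a constant $c_0>0$. Otherwise $|\sigma_{L_*}(s)|\ge\lambda+4\bar\delta$ on all of $I$, and we simply use $U\ge-\mathbf 1_I$. Integrating with respect to $\mu$,
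$$
\mu\nu_{L_*}(U(\phi_0))\ge c_0\,\mu\nu_{L_*}(\phi_0\in I)-(1+c_0)B.
$$
But $\mu(U(\phi_0))\le0$ by Proposition~\ref{states}. In view of \eqref{small} and \eqref{few}, this yields
$$
\rho\le C(L_n^{-\alpha}+\Sigma)+o(1)\rho.
$$
The part $\rho\sum_jL_j^{-\alpha}$ of $\Sigma$ is also $o(1)\rho$. Moving these terms to the left side gives \eqref{keybound}. \qed

\begin{thebibliography}{DMRR}
\bibitem[BW]{BW} D.~Belius and W.~Wu, \emph{Maximum of the Ginzburg--Landau fields}, Ann. Probab. 48 (2020); arXiv:1610.04195.
\bibitem[BB]{BB} E.~Bolthausen and D.~Brydges, \emph{Localization and decay of correlations for a pinned lattice free field in dimension two}, IMS Lecture Notes Monogr. Ser. 36 (2001).
\bibitem[BV]{BV} E.~Bolthausen and Y.~Velenik, \emph{Critical behavior of the massless free field at the depinning transition}, Comm. Math. Phys. 223 (2001).
\bibitem[BHL]{BHL} E.~Br\'ezin, B.~I.~Halperin and S.~Leibler, \emph{Critical wetting in three dimensions}, Phys. Rev. Lett. 50 (1983).
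\bibitem[C]{C} L.~Caffarelli, \emph{Monotonicity properties of optimal transportation and the FKG and related inequalities}, Comm. Math. Phys. 214 (2000).
\bibitem[CV]{CV} P.~Caputo and Y.~Velenik, \emph{A note on wetting transition for gradient fields}, Stochastic Process. Appl. 87 (2000).
\bibitem[DHZ]{DHZ} A.~Dembo, R.~Huang and T.~Zheng, \emph{Random walks among time increasing conductances: heat kernel estimates}, Probab. Theory Related Fields 175 (2019); arXiv:1705.07534.
\bibitem[DV]{DV} J.-D.~Deuschel and Y.~Velenik, \emph{Non-Gaussian surface pinned by a weak potential}, Probab. Theory Related Fields 116 (2000).
\bibitem[DMRR]{DMRR} F.~Dunlop, J.~Magnen, V.~Rivasseau and P.~Roche, \emph{Pinning of an interface by a weak potential}, J. Stat. Phys. 66 (1992).
\bibitem[FH]{FH} D.~S.~Fisher and D.~A.~Huse, \emph{Wetting transitions: a functional renormalization-group approach}, Phys. Rev. B 32 (1985).
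\bibitem[FS]{FS} T.~Funaki and H.~Spohn, \emph{Motion by mean curvature from the Ginzburg--Landau $\nabla\phi$ interface model}, Comm. Math. Phys. 185 (1997).
\bibitem[IV]{IV} D.~Ioffe and Y.~Velenik, \emph{A note on the decay of correlations under $\delta$-pinning}, Probab. Theory Related Fields 116 (2000).
\bibitem[L]{L} M.~Ledoux, \emph{The Concentration of Measure Phenomenon}, American Mathematical Society, 2001.
\bibitem[M]{M} J.~Miller, \emph{Fluctuations for the Ginzburg--Landau $\nabla\phi$ interface model on a bounded domain}, Comm. Math. Phys. 308 (2011).
\bibitem[S]{S} B.~Simon, \emph{The bound state of weakly coupled Schr\"odinger operators in one and two dimensions}, Ann. Physics 97 (1976).
\bibitem[V]{V} Y.~Velenik, \emph{Localization and delocalization of random interfaces}, Probab. Surv. 3 (2006).
\end{thebibliography}
\end{document}
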